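\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RP}{{\mathbb R}P}
\newcommand{\sys}{{\rm sys}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\len}{{\rm len}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{conjecture}{Uniformization conjecture}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Uniformization of Finsler Projective Planes]{Mixed Areas and the Uniformization of Finsler Projective Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every reversible Finsler metric on the projective plane is shown to be
conformal to an essentially unique metric with periodic geodesic flow. The
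conformal factor is of Sobolev class $W^{1,2}$ and the flow is defined almost
everywhere; near Riemannian metrics both are smooth. This proves a weak form of
the uniformization conjecture of \'Alvarez Paiva, and shows that the optimal
systolic ratio of every conformal class is $\pi/2$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Pu's inequality (\cite{Pu}) bounds the area of a Riemannian projective plane in
terms of its {\it systole,} the length of a shortest non-contractible loop:
\begin{equation}\label{Pu_inequality}
\sys^2(\RP^2,L) \leq \frac{\pi}{2}\, \vol(\RP^2,L) \ .
\end{equation}
The original proof has two steps. The uniformization theorem makes the metric
conformal to the round one, and an averaging argument shows that the round metric
is optimal in its conformal class.

By a different method, S. Ivanov (\cite{Ivanov}) proved (\ref{Pu_inequality}) for
reversible Finsler metrics and the Holmes-Thompson area. Equality then holds for
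all {\it Zoll metrics,} those whose geodesics are all closed with the same prime
length. These form an infinite-dimensional family (see \cite{Sabourau}). In
\cite{Alvarez}, J.C. \'Alvarez Paiva extended Pu's averaging step to Finsler
metrics conformal to a Zoll metric, and proposed a substitute for the first step.

\begin{conjecture}[\cite{Alvarez}]
Every reversible Finsler metric on $\RP^2$ becomes a Zoll metric after
multiplication by a suitable smooth positive function.
\end{conjecture}

A conformal change does not alter the shapes of the unit discs, which may vary
arbitrarily from point to point, and there is no complex structure to work with.
The main result of this paper is that the Zoll metric nevertheless exists, and is
unique, provided that the conformal factor is sought in a Sobolev space.

\begin{theorem}\label{main:1}
If $L$ is a reversible Finsler metric on $\RP^2$, there is a unique function
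$\rho \in W^{1,2}(\RP^2)$, positive almost everywhere, such that $F = \rho L$ has
the following properties:
\begin{itemize}
\item its systole equals one;
\item its unit cotangent bundle carries an action of $\R/\Z$, defined almost
everywhere and preserving the Liouville measure, whose orbits solve the geodesic
equation of $F$ and project to simple non-contractible loops of length one.
\end{itemize}
Any smooth Zoll metric conformal to $L$ is a constant multiple of $F$.
\end{theorem}

Here ``conformal'' means ``a multiple by a function''. Systoles and geodesics of
metrics with Sobolev coefficients are defined in Sections~\ref{loops}
and~\ref{flow}. The next result contains no generalized objects. It says that no
conformal class admits a better constant in (\ref{Pu_inequality}).

\begin{theorem}\label{main:2}
If $L$ is a continuous reversible Finsler metric on $\RP^2$, then
$$
\sup_{f} \frac{\sys^2(\RP^2, fL)}{\vol(\RP^2, fL)} = \frac{\pi}{2} \ ,
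$$
where $f$ ranges over the smooth positive functions. All maximizing sequences,
normalized to have systole one, converge in $L^2$ to the same function.
\end{theorem}

In other words, the extremal length of the family of non-contractible loops does
not depend on the Finsler metric. On an open set of metrics we obtain the
conjecture exactly as stated.

\begin{theorem}\label{main:3}
Every Riemannian metric on $\RP^2$ has a $C^\infty$ neighborhood in the space of
reversible Finsler metrics on which $\rho$ is smooth and positive, and $\rho L$ is
a Zoll metric in the classical sense.
\end{theorem}

We do not prove that $\rho$ is smooth, or even continuous, for every $L$. By
Theorem~\ref{main:1}, what remains of the conjecture is precisely the smoothness
and positivity of this one canonical function. To our knowledge, none of the three
theorems was previously known. The closest earlier work is the study by
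\'Alvarez Paiva and Balacheff (\cite{Alvarez-Balacheff}) of the systolic volume
near Zoll metrics. Non-smooth metrics in Pu's inequality have recently been
considered in \cite{Chaidez-Tanny} and \cite{Ikonen}.

The first part of the paper (Sections~\ref{areas}--\ref{extremal}) constructs
$\rho$. Duality and Ivanov's inequality give a probability measure on
non-contractible loops that covers the surface with small $L^2$ density. Any two
such loops meet, and this bounds the same density from below through Minkowski's
inequality for mixed areas. The two bounds coincide. The equality case of
Minkowski's inequality then forces the tangent directions of the loops to follow
the Liouville measure. The second part (Sections~\ref{Sobolev}--\ref{smooth})
deals with regularity.

Several ingredients are classical. The duality between conformal metrics and
measures on curves is Beurling's criterion (\cite{Ahlfors}), used in systolic
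geometry by Bavard (\cite{Bavard}); see \cite{ADS} for a general form. Metrics
defined by counting crossings go back to Busemann (see \cite{Alvarez-Berck}), and
area appears as a self-intersection number in the work of Bonahon
(\cite{Bonahon}) and Cossarini (\cite{Cossarini}). Our stability estimate is akin
to Mukhometov's (\cite{Mukhometov}), and we use it much as Brenier
(\cite{Brenier}) estimates the pressure of a generalized fluid flow. The capacity
argument in Section~\ref{positivity} is of a type familiar from \cite{HK}, and
Section~\ref{smooth} follows the Nash-Moser scheme of \cite{Guillemin} and
\cite{AMN}.

\section{Mixed areas of Finsler metrics}\label{areas}

Throughout the paper $M = \RP^2$, and all metrics are reversible. The round metric
of curvature one serves as a reference. We write $dx$ for its area element, $SM$
for its unit tangent bundle, and $|v \wedge w|$ for the area spanned by two tangent
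vectors. A {\it continuous metric\/} is a continuous function on $TM$ that is a
norm on each tangent plane. It is a {\it Finsler metric\/} if it is also smooth
outside the zero section and its unit circles have positive curvature. The letters
$C$ and $c$ denote positive constants that may depend on the metric $L$.

Let $Z$ be a seminorm on a Euclidean plane, and let $z(\theta)$ be its value on the
unit vector $e_\theta$. Then $\nu_Z := \frac14 (z + z'')\, d\theta$ is an even
positive measure on the unit circle, and
$$
Z(v) = \int |v \wedge w| \ d\nu_Z(w) \ .
$$
Every finite even positive measure arises in this way from exactly one seminorm. If
$G$ is even and positively homogeneous of degree one, set
$$
[Z,G] := \int G \ d\nu_Z \ .
$$
We have $|[Z,G]| \leq \frac{\pi}{2} |Z|_\infty |G|_\infty$, where
$|\cdot|_\infty$ is the supremum of the absolute value on the unit circle. For two
seminorms, $[Z,G]$ is symmetric and equals half the mixed area of their dual unit
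discs. {\it Minkowski's inequality\/} (see \cite{Schneider}) states that for a
seminorm $Z$ and a norm $L$,
\begin{equation}\label{Minkowski}
[Z,Z]\,[L,L] \leq [Z,L]^2 \ ,
\end{equation}
with equality only if $Z$ is a multiple of $L$.

\begin{definition}
An {\it $L^2$ metric\/} on $M$ is a Borel field of seminorms $Z$ such that
$x \mapsto |Z_x|_\infty$ is square integrable. We set
$$
\langle Z, G \rangle := \int_M [Z_x,G_x] \ dx \ .
$$
\end{definition}

The Holmes-Thompson area of $L$ is the symplectic volume of its unit codisc bundle
divided by $\pi$, so that $\vol(M,L) = \frac{2}{\pi}\langle L,L \rangle$. In this
notation Ivanov's theorem reads as follows.

\begin{theorem}[Ivanov, {\cite[Theorem 3]{Ivanov}}]\label{Ivanov}
Every Finsler metric on $M$ satisfies $\sys(L)^2 \leq \langle L,L \rangle$.
\end{theorem}

By uniform approximation this holds for all continuous metrics. Once $L$ is fixed,
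we write $dm := [L,L]\, dx$ and denote the inner product and norm of $L^2(M,m)$ by
$(\cdot\,,\cdot)$ and $\|\cdot\|$. Thus $\langle fL, f'L \rangle = (f,f')$.

If $L$ is a Finsler metric and $l(\theta) = L(e_\theta)$, then $\nu_L$ has a smooth
positive density. The unit covector that corresponds to the direction $e_\theta$ is
$p = l e_\theta + l' e_\theta^\perp$, and $p \wedge dp = l(l+l'')\, d\theta$.
Therefore, when the unit cotangent bundle of $F = \rho L$ is identified with $SM$,
its Liouville measure is a constant multiple of
\begin{equation}\label{Liouville}
F \, d\nu_F \, dx \ .
\end{equation}

\section{Measures on loops}\label{loops}

Let $\Lambda$ be the space of non-contractible Lipschitz loops
$\gamma : \R/\Z \rightarrow M$ of constant round speed, with the uniform topology.
Other rectifiable loops will be reparameterized without comment. We write
$\len_G(\gamma) := \int G(\dot\gamma)\, dt$. A finite measure $\mu$ on $\Lambda$,
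of total mass $|\mu|$, has a {\it length measure\/} on $M$: the measure of a set is
the $\mu$-integral of the round length that $\gamma$ spends in it.

\begin{definition}
The measure $\mu$ is {\it diffuse\/} if its length measure has a square integrable
density.
\end{definition}

In that case the unit tangent vectors $\pm\dot\gamma/|\dot\gamma|$ define a measure
on $SM$ of the form $\nu_x \, dx$, with $\nu_x$ even. We let $Z_\mu$ be the $L^2$
metric that corresponds to the measures $\nu_x$. By construction,
\begin{equation}\label{mean_length}
\int \len_G(\gamma) \ d\mu = \langle Z_\mu, G \rangle
\end{equation}
for every Borel function $G \geq 0$ on $TM$ that is even and homogeneous of degree
one. In particular, changing $G$ over a null subset of $M$ does not affect the
length of $\mu$-almost any loop.

\begin{definition}
The {\it systole\/} of an $L^2$ metric $F$ is the largest number $s$ such that, for
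every diffuse measure $\mu$, almost every loop satisfies $\len_F(\gamma) \geq s$.
\end{definition}

For continuous metrics this is the usual systole, because applying a small random
rotation to a fixed loop produces a diffuse measure.

The following lemma expresses the fact that any two non-contractible loops in the
projective plane meet.

\begin{lemma}[Crossing inequality]\label{crossing}
If $\mu$ and $\mu'$ are diffuse, then
$$
\langle Z_\mu, Z_{\mu'} \rangle \geq |\mu|\, |\mu'| \ .
$$
In particular, $\sys(Z_\mu) \geq |\mu|$.
\end{lemma}

\begin{proof}
Give $SO(3)$ the bi-invariant metric for which the orbit maps onto $M$ are
Riemannian submersions, and let $\psi$ be a continuous probability density on
$SO(3)$. For $\gamma,\gamma' \in \Lambda$, consider the set of triples $(t,t',g)$
with $g\gamma'(t') = \gamma(t)$. Its projection to $SO(3)$ is onto, since $\gamma$
and $g\gamma'$ have non-zero intersection number modulo two. At $\gamma(t)$, the
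derivatives of $g$ in the three parameters are an infinitesimal rotation of unit
speed and Killing fields with values $\dot\gamma(t)$ and $-g_*\dot\gamma'(t')$. The
area formula therefore gives
$$
1 \leq \iint \int_{\{g \,:\, g\gamma'(t') = \gamma(t)\}}
\psi(g)\, |\dot\gamma(t) \wedge g_*\dot\gamma'(t')| \ dg \, dt \, dt' \ ,
$$
where the inner integral is taken with respect to arclength. Integrating with
respect to $\mu \times \mu'$, we obtain
$$
|\mu|\,|\mu'| \leq \int_{SO(3)} \psi(g)\, \langle Z_\mu, g_* Z_{\mu'} \rangle \ dg \ .
$$
The function $g \mapsto \langle Z_\mu, g_* Z_{\mu'} \rangle$ is continuous, by the
continuity of translations in $L^2$. Letting $\psi$ concentrate at the identity
proves the inequality. The last assertion follows by applying it, together with
(\ref{mean_length}), to all restrictions of $\mu'$.
\end{proof}

We shall also need a standard fact about Sobolev functions (see \cite{Fuglede}).

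\begin{lemma}\label{Fuglede}
Let $\mu$ be diffuse and let $u \in W^{1,2}(S^2)$. Along the lifts of $\mu$-almost
every loop, $u$ agrees almost everywhere with an absolutely continuous function
whose derivative is $du(\dot\gamma)$.
\end{lemma}

\begin{proof}
Choose smooth functions $u_k$ with $\sum \|u_k - u\|_{W^{1,2}} < \infty$. By
(\ref{mean_length}), the function $\sum (|u_k - u| + |du_k - du|)$ is integrable
along almost every lift.
\end{proof}

\section{The extremal metric of a conformal class}\label{extremal}

In this section $L$ is only assumed to be a continuous metric. The main result is:

\begin{theorem}\label{existence}
There exist a non-negative function $\rho \in L^2(M)$ and a diffuse probability
measure $\mu$ such that $Z_\mu = \rho L$. The metric $F := \rho L$ satisfies
$\sys(F) = 1$ and $\langle F,F \rangle = 1$, and $\mu$-almost every loop has
$F$-length one.
\end{theorem}

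For a diffuse measure $\mu$, put $b_\mu := [Z_\mu,L]/[L,L]$. Then
$\int \len_{fL} \, d\mu = (f, b_\mu)$. The proof of the theorem rests on an
alternative.

\begin{lemma}\label{alternative}
For every $a > 0$, either there is a diffuse probability measure $\mu$ with
$\|b_\mu\| \leq a$, or there is a continuous positive function $f$ with
$\sys(fL) > a\|f\|$.
\end{lemma}

\begin{proof}
Each loop defines a measure $\lambda_\gamma$ on $M$ by
$\int f \, d\lambda_\gamma = \len_{fL}(\gamma)$. Let $\mathcal V$ be the weak-$*$
closure of the set of measures that dominate some finite convex combination of the
$\lambda_\gamma$. Let $\mathcal K$ be the weak-$*$ compact convex set of measures
$b\, dm$ with $b \geq 0$ and $\|b\| \leq a$.

If these sets are disjoint, the Hahn-Banach theorem gives a continuous function $f$
whose infimum over $\mathcal V$ exceeds its supremum over $\mathcal K$. Since
$\mathcal V$ is stable under the addition of positive measures, $f \geq 0$. Hence
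$\inf_\gamma \len_{fL}(\gamma) > a\|f\|$, and it remains to add a small constant
to $f$.

Otherwise some $b\, dm \in \mathcal K$ lies in $\mathcal V$. There are then finitely
supported probability measures $\mu_k$ on $\Lambda$ with
$\limsup \int \len_{fL} \, d\mu_k \leq (f,b)$ for every continuous $f > 0$. Their
mean lengths are bounded, so by the Arzel\`a-Ascoli theorem they form a tight
sequence on $C(\R/\Z,M)$. Any limit $\mu$ is carried by non-contractible loops.
Lower semicontinuity of length gives $\int \len_{fL} \, d\mu \leq (f,b)$. After
reparameterization, $\mu$ is diffuse and $b_\mu \leq b$.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{existence}.\ }
By Lemma~\ref{crossing} and Minkowski's inequality, every diffuse probability
measure satisfies
\begin{equation}\label{chain}
1 \leq \langle Z_\mu, Z_\mu \rangle \leq \int_M \frac{[Z_\mu,L]^2}{[L,L]} \ dx
= \|b_\mu\|^2 \ .
\end{equation}
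On the other hand, Theorem~\ref{Ivanov} excludes the second alternative of
Lemma~\ref{alternative} when $a = 1$. So there is a measure $\mu$ with
$\|b_\mu\| \leq 1$, and for it equality holds throughout (\ref{chain}). The equality
case of (\ref{Minkowski}) yields $Z_\mu = \rho L$ almost everywhere, with
$\rho = b_\mu$.

By Lemma~\ref{crossing}, $\sys(F) \geq 1$. The mean $F$-length of the loops of $\mu$
is $\langle F,F \rangle = 1$, so almost all of them have length one and
$\sys(F) = 1$.
\qed

\medskip

For every non-negative $f \in L^2(M)$ we now have
\begin{equation}\label{averaging}
\sys(fL) \leq \int \len_{fL} \ d\mu = (f,\rho) \leq \|f\| \ .
\end{equation}
This is the averaging inequality of \cite{Alvarez}, with $(f,\rho)$ as the dual
mixed volume. It does not give a new proof of Theorem~\ref{Ivanov}, which was used
above.

\medskip

\noindent
{\it Proof of Theorem~\ref{main:2}.\ }
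The ratio in question is $\frac{\pi}{2}\sys(fL)^2/\|f\|^2$, which is at most
$\pi/2$. For $a < 1$, inequality (\ref{chain}) excludes the first alternative of
Lemma~\ref{alternative}. Thus $\sys(fL) > a\|f\|$ for some positive $f$, which can
be taken smooth. Finally, if $\sys(f_k L) = 1$ and $\|f_k\| \rightarrow 1$, then
(\ref{averaging}) gives $\|f_k - \rho\|^2 \leq \|f_k\|^2 - 1 \rightarrow 0$.
\qed

\begin{proposition}[Uniqueness]\label{uniqueness}
Let $f \in L^2(M)$ be non-negative with $\sys(fL) = 1$. Suppose that there is a
diffuse probability measure $\mu'$, carried by loops of $fL$-length one, such that
$Z_{\mu'} = \kappa fL$ for a constant $\kappa$. Then $f = \rho$.
\end{proposition}

\begin{proof}
The mean $fL$-length for $\mu'$ is $\kappa\|f\|^2 = 1$. Since $\sys(F) = 1$, we have
$\kappa (f,\rho) \geq 1$, that is, $(f,\rho) \geq \|f\|^2$. By (\ref{averaging}),
also $(f,\rho) \geq 1 = \|\rho\|^2$. Adding these inequalities gives
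$\|f - \rho\|^2 \leq 0$.
\end{proof}

For continuous metrics, $\rho$ need be neither continuous nor positive. Consider the
M\"obius band obtained from $[0,1] \times [-\frac12,\frac12]$ by identifying $(0,y)$
with $(1,-y)$, with the norm $\max(|\dot x|,|\dot y|)$. Cap it with a disc and extend
the metric continuously. If $f$ is the indicator function of the band, then
$\|f\| = 1$ and every non-contractible loop has $fL$-length at least one. By
(\ref{averaging}), $\rho = f$. The next two sections show that this cannot happen
for Finsler metrics.

\section{Stability and Sobolev regularity}\label{Sobolev}

The extremal metric depends on the conformal class in a controlled way. For two
continuous metrics, consider the conformally invariant function on $M$
$$
\Delta(L_1,L_2) := \frac{[L_1,L_2]}{\sqrt{[L_1,L_1]\,[L_2,L_2]}} - 1 \ ,
$$
which is non-negative by Minkowski's inequality.

\begin{theorem}\label{stability}
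Let $F_1$ and $F_2$ be the extremal metrics of $L_1$ and $L_2$, and set
$a_i := \sqrt{[F_i,F_i]}$. Then
$$
\int_M (a_1 - a_2)^2 \ dx \leq 2 \max_M \Delta(L_1,L_2) \ .
$$
\end{theorem}

\begin{proof}
We have $\int a_i^2 \, dx = 1$, and Lemma~\ref{crossing} gives
$$
1 \leq \langle F_1,F_2 \rangle = \int_M a_1 a_2 (1 + \Delta) \ dx \ .
$$
Hence $\int (a_1-a_2)^2 \, dx = 2 - 2\int a_1a_2 \, dx \leq 2 \int a_1a_2\Delta \, dx
\leq 2\max \Delta$.
\end{proof}

\begin{corollary}\label{H1}
If $L$ is a Finsler metric, then $\rho \in W^{1,2}(M)$.
\end{corollary}

\begin{proof}
For $g \in SO(3)$, the extremal metric of $g^*L$ is $g^*F$. The function
$(x,g) \mapsto \Delta(L,g^*L)(x)$ is smooth, non-negative, and zero at $g = e$. It is
therefore at most $C\, {\rm dist}(g,e)^2$. By the theorem, $a := \rho\sqrt{[L,L]}$
satisfies
$$
\|a \circ g - a\|_{L^2} \leq C\, {\rm dist}(g,e) \ .
$$
Thus the derivatives of $a$ along all Killing fields lie in $L^2$.
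\end{proof}

\section{Positivity of the conformal factor}\label{positivity}

From now on $L$ is a Finsler metric, and $\rho$, $\mu$, and $F$ are those of
Theorem~\ref{existence}. We use the same symbols for the lifts of $\rho$ and $F$ to
the sphere.

\begin{theorem}\label{positive}
The function $\rho$ is positive almost everywhere.
\end{theorem}

The idea is to apply the crossing inequality to subfamilies of loops. Loops that
pass close to a given point are nearly radial, so they have little room to cross one
another, and there cannot be many of them. This bounds the growth of area in the
metric $F$.

\begin{lemma}\label{growth}
Let $u \in W^{1,2}(S^2)$ be an odd function with $|du| \leq F$ on almost every
tangent plane. For every $t > 0$, the set
$E_t := \{ |u| \geq \frac12 - t \} \subset M$ satisfies
$$
\int_{E_t} \rho^2 \ dx \leq C t^2 \ .
$$
\end{lemma}

\begin{proof}
Let $A$ be the set of loops that spend positive time in $E_t$, and let $Z$ be the
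metric associated with the restriction of $\mu$ to $A$. Then
$\nu_Z \leq \nu_F = \rho\, \nu_L$, with equality almost everywhere on $E_t$.

The function $D := F - |du|$ is well defined and non-negative on $TM$. A loop in $A$
lifts to a path along which $u$ goes from a value at least $\frac12 - t$ to its
negative. By Lemma~\ref{Fuglede}, almost every such loop has
$\len_D(\gamma) \leq 2t$. Therefore
\begin{equation}\label{deficit}
\langle Z,D \rangle \leq 2t\, \mu(A) \ .
\end{equation}

We claim that $[Z,Z] \leq C[Z,D]$ almost everywhere. This is trivial where
$\rho = 0$. Elsewhere $du/\rho$ lies in the dual unit disc of $L$. As the unit
circles of $L$ have positive curvature, there is an angle $\theta_0$ with
$$
D(e_\theta) \geq c\rho \sin^2(\theta - \theta_0) \ .
$$
Let $\nu := \nu_Z/\rho$, let $n$ be its mass, and put
$I := \int \sin^2(\theta - \theta_0)\, d\nu$. Since $\nu \leq C\, d\theta$, we have
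$I \geq c\,n^3$. Using
$|\sin(\theta-\theta')| \leq |\sin(\theta-\theta_0)| + |\sin(\theta'-\theta_0)|$ and
the Cauchy-Schwarz inequality, we find
$$
[Z,Z] = \rho^2 \iint |\sin(\theta - \theta')| \ d\nu \, d\nu
\leq 2\rho^2 n^{3/2} I^{1/2} \leq C\rho^2 I \leq C[Z,D] \ ,
$$
as claimed.

Lemma~\ref{crossing} and (\ref{deficit}) now give
$\mu(A)^2 \leq \langle Z,Z \rangle \leq Ct\,\mu(A)$. Hence $\mu(A) \leq Ct$, and
$\int_{E_t} \rho^2 \, dm \leq \langle Z,Z \rangle \leq Ct^2$.
\end{proof}

Fix a point $o \in S^2$ and let $B_r$ be the round disc of small radius $r$ about
$o$. By the coarea formula, there is a constant $\kappa$ such that for every
continuous $f > 0$ some circle $\partial B_{r'}$, with $r < r' < 2r$, has $fL$-length
at most $\kappa r^{-1}\int_{B_{2r}} f \, dx$. Set
$$
\delta(r) := \frac{\kappa}{r} \int_{B_{2r}} \rho \ dx \ .
$$
Since $\rho \in L^2$, this tends to zero with $r$.

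\begin{lemma}\label{two_bounds}
There is a constant $N$ such that, for all small $r$,
$$
\int_{B_r} \rho^2 \ dx \leq C\delta(r)^2 \quad \mbox{and} \quad \delta(r) \geq r^N \ .
$$
\end{lemma}

\begin{proof}
It suffices to prove both bounds with $\delta(r)$ replaced by an arbitrary number
$\delta \in (\delta(r),\frac12)$. By Theorem~\ref{main:2} and its proof, there are
smooth positive functions $f_k \rightarrow \rho$ in $L^2$ with $\sys(f_kL) = 1$. For
large $k$ there is a round disc $D_k$, with $B_r \subset D_k \subset B_{2r}$, whose
boundary has $f_kL$-length less than $\delta$. Let $h_k$ be the $f_kL$-distance to
$D_k$ on the sphere. Antipodal points are at distance at least one, so
$h_k \geq 1 - \delta$ on $-D_k$.

Truncate the odd function $\frac12(h_k(-x) - h_k(x))$ at the values
$\pm\frac12(1-\delta)$. The resulting functions are $1$-Lipschitz for $f_kL$, and so
are bounded in $W^{1,2}$. A weak limit $u$ is odd and satisfies
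$$
|du| \leq F \ , \qquad |u| \leq \tfrac12(1-\delta) \ , \qquad
u = \tfrac12(1-\delta) \ \mbox{ on } B_r \ .
$$
Lemma~\ref{growth} with $t = \delta/2$ gives the first bound.

For the second, let $\psi := \log(\frac12 - u)$. Applying Lemma~\ref{growth} to each
dyadic range of $\frac12 - u$, we obtain
$$
\|d\psi\|_{L^2}^2 \leq C\int_{S^2} \frac{\rho^2}{(\frac12 - u)^2} \ dx
\leq C\log(1/\delta) \ .
$$
We have $\psi \geq -\log 2$ on at least half of the sphere. By the Poincar\'e
inequality, the mean of $\psi$ is at least $-\log 2 - C\|d\psi\|_{L^2}$. On $B_r$ we
have $\psi = \log(\delta/2)$. In dimension two, the means of a function over $B_r$
and over $S^2$ differ by at most $C\sqrt{\log(1/r)}\,\|d\psi\|_{L^2}$. Therefore
$$
\log(1/\delta) \leq C\sqrt{\log(1/r)\log(1/\delta)} \ ,
$$
which is the second bound.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{positive}.\ }
If the zero set of $\rho$ has positive measure, take $o$ to be one of its density
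points. By the Cauchy-Schwarz inequality and the first bound of
Lemma~\ref{two_bounds},
$$
\delta(r) \leq \frac{\kappa}{r}\, \big|B_{2r} \cap \{\rho > 0\}\big|^{1/2}
\Big( \int_{B_{2r}} \rho^2 \ dx \Big)^{1/2} = o(1)\, \delta(2r) \ .
$$
Then $\delta(2^{-j})$ decays faster than any power of $2^{-j}$, contradicting the
second bound.
\qed

\section{Periodicity of the geodesic flow}\label{flow}

Fix Borel representatives of $\rho$ and $d\rho$.

\begin{definition}
A {\it geodesic\/} of $F = \rho L$ is a regular $C^1$ curve $\gamma$ along which
$\rho$ agrees almost everywhere with a positive absolutely continuous function, and
whose momentum $p = \rho\, L_v(\gamma,\dot\gamma)$ is absolutely continuous and
satisfies, in local coordinates and for almost all times,
\begin{equation}\label{Euler-Lagrange}
\dot p = \rho\, L_x(\gamma,\dot\gamma) + L(\gamma,\dot\gamma)\, d\rho \ .
\end{equation}
\end{definition}

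This is the Euler-Lagrange equation of $F$. We first show that almost all shortest
loops satisfy it.

\begin{lemma}\label{geodesics}
Let $\mu'$ be a measure on $\Lambda$, carried by loops of $F$-length one, whose
length measure is at most a constant times that of $\mu$. Then $\mu'$-almost every
loop is a geodesic of $F$.
\end{lemma}

\begin{proof}
We may choose the starting points of the loops uniformly at random. Then, for every
$t$, the distribution of $\gamma(t)$ weighted by the speed of $\gamma$ is the length
measure of $\mu'$. Its density $\beta$ satisfies $\beta \leq C'\rho$ for some
constant $C'$.

Let $Y_t$, $t \in \R/\Z$, be a smooth family of vector fields with flows
$\varphi_t^\epsilon$, and set $\gamma_\epsilon(t) := \varphi_t^\epsilon(\gamma(t))$.
The speed of $\gamma$ is at least $\pi$, so for small $\epsilon$ the speed of
$\gamma_\epsilon$ is comparable to it. The distribution of $\gamma_\epsilon$ is
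therefore diffuse, and $\len_F(\gamma_\epsilon) \geq 1 = \len_F(\gamma)$ almost
surely.

By Corollary~\ref{H1}, $(\rho \circ \varphi_t^\epsilon - \rho)/\epsilon$ converges to
$d\rho(Y_t)$ in $L^2(M)$, uniformly in $t$. As $\beta \in L^2$, the quotients
$(\len_F(\gamma_\epsilon) - \len_F(\gamma))/\epsilon$ converge in $L^1(\mu')$ to the
first variation
$$
\int \Big( L\, d\rho(Y_t) + \rho\, L_x \cdot Y_t
+ \rho\, L_v \cdot \frac{d}{dt} Y_t(\gamma(t)) \Big) \ dt \ .
$$
Since $\epsilon$ may have either sign, this vanishes almost surely. Using a countable
$C^1$-dense set of families $Y_t$, we conclude that almost every loop satisfies
(\ref{Euler-Lagrange}) in the sense of distributions. Its right-hand side is
integrable, so $p$ is absolutely continuous.

By Lemma~\ref{Fuglede}, $\rho \circ \gamma$ may be taken to be absolutely continuous.
The mean total variation of $\min(\rho \circ \gamma, \epsilon)$ is at most
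$$
\int_{\{\rho < \epsilon\}} |d\rho|\, \beta \ dx \leq
C'\epsilon \int_{\{\rho < \epsilon\}} |d\rho| \ dx = o(\epsilon) \ .
$$
A loop along which $\rho$ takes both the values $0$ and $\epsilon$ contributes at
least $\epsilon$. Since $\rho$ does not vanish identically along a loop of length
one, it follows that $\rho \circ \gamma > 0$ almost surely. Finally, the direction of
$\dot\gamma$ is a smooth function of $(\gamma,p)$ for $p \neq 0$, and so $\gamma$ is
of class $C^1$.
\end{proof}

\begin{lemma}\label{once}
Almost every loop of $\mu$ is simple. For $\mu \times \mu$-almost every pair of
loops, if they cross transversely at some point, then they have no other point in
common.
\end{lemma}

\begin{proof}
A geodesic in $\Lambda$ that is not simple contains a strictly shorter
non-contractible loop. If such geodesics had positive measure, a measurable choice of
these shorter loops would give a diffuse measure contradicting $\sys(F) = 1$.

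Two simple non-contractible loops with two common points are cut by them into four
arcs. These can be reassembled into two non-contractible loops, each made of one arc
from each of the original loops. Make this choice measurably on the set of pairs that
have a transverse crossing and a second common point. The resulting measures have
length measure at most twice that of $\mu$. The two new loops have length at least
one almost surely, and their lengths add up to two. By Lemma~\ref{geodesics} they are
almost surely of class $C^1$. But they have a corner at the transverse crossing, so
this set of pairs is null.
\end{proof}

Now parameterize the loops of $\mu$ by $F$-arclength, with a uniformly distributed
starting point and a random orientation. This defines a shift-invariant probability
measure $\hat\mu$ on $C^1$ loops. Since $Z_\mu = F$, the initial direction
$z \in SM$ is distributed according to the Liouville measure (\ref{Liouville}). We
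denote this measure by $\lambda$, and the conditional measures of $\hat\mu$ by
$\hat\mu_z$.

\begin{lemma}\label{deterministic}
For $\lambda$-almost every $z$, the measure $\hat\mu_z$ is carried by a single loop.
\end{lemma}

\begin{proof}
Let $c_1 \neq c_2$ be two simple loops, parameterized by arclength, with the same
initial direction. They have different images, so $c_1(t_0) \notin c_2$ for some
$t_0 \in (0,1)$. Let $U_1$ and $U_2$ be small uniform neighborhoods of $c_1$ and
$c_2$. Lift their elements to the oriented sphere, starting near a fixed lift of
$c_1(0)$. For $\gamma_i \in U_i$, the intersection number $J$ of the arc
$\tilde\gamma_1|_{[t_0-1,t_0]}$ with the closed curve $\tilde\gamma_2|_{[0,2]}$ does
not depend on $\gamma_1$ and $\gamma_2$.

Suppose that the lemma is false. By separability and inner regularity, there are such
neighborhoods, and sets $K_i \subset U_i$ compact in the $C^1$ topology, for which
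$$
S := \{ z : \hat\mu_z(K_1) > 0 \mbox{ and } \hat\mu_z(K_2) > 0 \}
$$
has positive measure. By Fubini's theorem, the support of $\lambda|_S$ contains two
non-parallel directions $z$ and $z'$ with the same base point.

With positive probability, two independent loops $\gamma_1 \in K_1$ and
$\gamma_2 \in K_2$ start as close as we wish to $z$ and $z'$, respectively. By
equicontinuity of their velocities, they then cross transversely at small times.
According to Lemma~\ref{once}, this is almost surely their only common point. Hence
$J$ is the sign of the basis $(z,z')$. Exchanging the roles of $z$ and $z'$ shows
that $J$ also has the opposite sign, a contradiction.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{main:1}.\ }
The function $\rho$ is in $W^{1,2}$ by Corollary~\ref{H1}, it is positive almost
everywhere by Theorem~\ref{positive}, and $\sys(F) = 1$. Let $\gamma_z$ be the loop
given by Lemma~\ref{deterministic}, and let $\phi_t(z)$ be its direction at time $t$.
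The shift invariance of $\hat\mu$ implies that $\phi_t$ preserves $\lambda$ and that
$\phi_{s+t} = \phi_s \circ \phi_t$ almost everywhere. By Lemmas~\ref{geodesics}
and~\ref{once}, almost every $\gamma_z$ is a simple non-contractible geodesic of
length one.

If $fL$ has the same properties, its normalized Liouville measure defines a measure
$\mu'$ on $\Lambda$. By (\ref{Liouville}), $\mu'$ is diffuse and $Z_{\mu'}$ is a
constant multiple of $fL$. Proposition~\ref{uniqueness} gives $f = \rho$.

Lastly, the prime closed geodesics of a smooth Zoll metric are freely homotopic and
have the same length, and one of them realizes the systole. After scaling, the
preceding paragraph applies to it.
\qed

\medskip

Conversely, if $\rho$ is smooth and positive, then $\phi_t$ is the usual geodesic
flow. Its time-one map is the identity almost everywhere, hence everywhere, and
$\rho L$ is a Zoll metric.

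\section{Smooth uniformization near Riemannian metrics}\label{smooth}

By the classical uniformization theorem, it is enough to prove Theorem~\ref{main:3}
near the round metric. We use the terminology of \cite{Hamilton}, where composition,
inversion of diffeomorphisms, and differential operators are shown to be smooth tame
maps. We also use two results from that paper:
\begin{itemize}
\item if a smooth tame family of invertible linear maps has a tame family of
inverses, the latter is smooth tame (Theorem II.3.1.1);
\item a smooth tame map between tame spaces whose derivative has a smooth tame family
of right inverses is locally surjective (Theorem III.1.1.3).
\end{itemize}

Let $\Gamma$ be the dual projective plane and let
$P := \{(x,\ell) \in M \times \Gamma : x \in \ell\}$, with projections $\tau$ to $M$
and $q$ to $\Gamma$. Homogeneous spaces will carry their invariant probability
measures. For a diffeomorphism $\Phi$ of $P$, define
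$T_\Phi : C^\infty(M) \rightarrow C^\infty(\Gamma)$ by averaging
$f \circ \tau \circ \Phi^{-1}$ over the fibers of $q$.

\begin{proposition}\label{Funk}
For $\Phi$ near the identity, $T_\Phi$ has a smooth tame family of right inverses.
\end{proposition}

\begin{proof}
Let $S_\Phi g$ be the average of $g \circ q \circ \Phi$ over the fibers of $\tau$. We
shall invert $T_\Phi S_\Phi$. Let $W$ be the manifold of triples $(\ell,x,\ell')$
with $x \in \ell \cap \ell'$, and write $a = (x,\ell)$ and $b = (x,\ell')$. If
$J_\Phi$ is the Jacobian of $\Phi$, then for $k,g \in C^\infty(\Gamma)$,
\begin{equation}\label{pairing}
\int_\Gamma k \, T_\Phi S_\Phi g = \int_W k(q\Phi a)\, g(q\Phi b)\, J_\Phi(a) \ .
\end{equation}

Represent the lines $q\Phi a$ and $q\Phi b$ locally by unit normal vectors in $\R^3$.
Their cross product vanishes on the hypersurface $a = b$, so it is smoothly divisible
by the sine of the angle from $\ell$ to $\ell'$. For $\Phi = {\rm id}$ the quotient
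is a unit vector representing $x$. For nearby $\Phi$ it is therefore non-zero, and it
represents a point $x'$ on both lines. Thus
$$
\Psi_\Phi(\ell,x,\ell') := (q\Phi a, x', q\Phi b)
$$
is a diffeomorphism of $W$, close to the identity and smooth tame in $\Phi$. Changing
variables by $\Psi_\Phi$ in (\ref{pairing}), we find that
$T_\Phi S_\Phi = N[w_\Phi]$. Here $w_\Phi \in C^\infty(W)$ is smooth tame in $\Phi$,
$w_{\rm id} = 1$, and $N[w]g(\ell)$ denotes the average of
$w(\ell,x,\ell')\, g(\ell')$ over $x \in \ell$ and $\ell' \ni x$.

The operators $T = T_{\rm id}$ and $S = S_{\rm id}$ are the Funk transform. Its
eigenvalue on spherical harmonics of degree $2j$ is the Legendre value $P_{2j}(0)$,
whose modulus is comparable to $(1+j)^{-1/2}$. So both are isomorphisms
$H^s \rightarrow H^{s+1/2}$. If $w = w_1(\ell)w_2(x)w_3(\ell')$, then
$N[w]g = w_1 T(w_2 S(w_3 g))$. Extending a general $w$ to
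$\Gamma \times M \times \Gamma$ and expanding it in spherical harmonics, we obtain an
integer $n$ such that
$$
\|N[w]g\|_{H^1} \leq C\|w\|_{C^n}\|g\|_{L^2} \ .
$$
Hence $N[w] : L^2 \rightarrow H^1$ is invertible, with uniformly bounded inverse,
when $\|w - 1\|_{C^n}$ is small.

For an infinitesimal rotation $Y$ we have $N[w]Yg = YN[w]g - N[Yw]g$. By difference
quotients and induction, $g$ is smooth if $N[w]g$ is, and
$$
\|g\|_{H^k} \leq C_k \Big( \|N[w]g\|_{H^{k+1}}
+ \sum_{j=1}^{k} \|w\|_{C^{n+j}} \|g\|_{H^{k-j}} \Big) \ .
$$
Interpolation bounds each term of the sum by
$\epsilon\|g\|_{H^k} + C_{k,\epsilon}\|w\|_{C^{n+k}}\|g\|_{L^2}$. This yields the tame
estimate
$$
\|g\|_{H^k} \leq C_k \big( \|N[w]g\|_{H^{k+1}} + \|w\|_{C^{n+k}} \|N[w]g\|_{H^1} \big) \ .
$$
Continuity of $N[w]^{-1}$ in $w$ follows from this estimate and the resolvent
identity. The family $S_\Phi N[w_\Phi]^{-1}$ is the required one.
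\end{proof}

\noindent
{\it Proof of Theorem~\ref{main:3}.\ }
Let $\Sigma$ be the round unit cotangent bundle, with canonical form $\alpha$, Reeb
field $R$, and involution $\iota(p) = -p$. Then $\Sigma/\iota = P$, and the Reeb
orbits project to the fibers of $q$. Consider the smooth tame map
$$
{\mathcal P}(\Phi,\sigma) := e^{-\sigma}\, \Phi^*\alpha \ ,
$$
where $\sigma \in C^\infty(M)$ and $\Phi$ is a diffeomorphism of $\Sigma$ that
commutes with $\iota$ and is near the identity. Such diffeomorphisms are
parameterized by $\iota$-invariant vector fields through the exponential map. The
map ${\mathcal P}$ takes values in the tame space of $1$-forms $\beta$ with
$\iota^*\beta = -\beta$.

If $\eta := \delta\Phi \circ \Phi^{-1}$ and $f := \delta\sigma$, the derivative of
${\mathcal P}$ is
$e^{-\sigma}\Phi^*({\mathcal L}_\eta\alpha - (f \circ \tau \circ \Phi^{-1})\alpha)$.
To find a right inverse, we must solve
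$$
{\mathcal L}_\eta\alpha - (f \circ \tau \circ \Phi^{-1})\,\alpha = \beta \ .
$$
Write $\eta = uR + \eta'$ with $\alpha(\eta') = 0$, so that
${\mathcal L}_\eta\alpha = du + d\alpha(\eta',\cdot)$. Evaluating the equation on $R$
gives
$$
Ru = f \circ \tau \circ \Phi^{-1} + \beta(R) =: h \ .
$$
The function $h$ is $\iota$-invariant. Proposition~\ref{Funk} lets us choose $f$ so
that $h$ has mean zero on every Reeb orbit. If $\chi_t$ is the Reeb flow, then
$u := \frac{1}{\pi}\int_0^\pi t\, (h \circ \chi_t) \, dt$ is the unique solution with
mean zero on every orbit, and hence $u \circ \iota = -u$. The restriction of the
equation to $\ker\alpha$ now determines an $\iota$-invariant $\eta'$ algebraically.
All these operations are smooth tame, so the image of ${\mathcal P}$ contains a
neighborhood of $\alpha$.

Let $L$ be close to the round metric and let $H$ be its dual norm. Then
$\alpha/H = {\mathcal P}(\Phi,\sigma)$ for some $\Phi$ and $\sigma$, that is,
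$e^\sigma\alpha/H = \Phi^*\alpha$. The Reeb flow of the left-hand side is the
geodesic flow of $e^\sigma L$, which is therefore conjugate to the round geodesic
flow. Thus $e^\sigma L$ is a Zoll metric, and by Theorem~\ref{main:1}, $\rho$ is a
constant multiple of $e^\sigma$.
\qed

\end{document}
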